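# A complete expansion for the distribution of primes in short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freiberg showed, under a uniform Hardy–Littlewood hypothesis, that the number of primes in an interval of length $H\asymp\log N$ is Poisson up to an explicit correction of size $(\log H)/H$. Under the same hypothesis we obtain an expansion to all orders in total variation, with sharp remainder, and we determine all terms down to size $H^{-2}$. The main input is an unconditional asymptotic formula for every odd Montgomery–Soundararajan sum $R_k(h)$. This proves a conjecture of Lemke Oliver–Soundararajan and Kuperberg.

## 1. Introduction

Let $\mathfrak S$ be the Hardy–Littlewood singular series, and let $\mathfrak S_0(\mathcal D)=\sum_{\mathcal J\subseteq\mathcal D}(-1)^{|\mathcal D\setminus\mathcal J|}\mathfrak S(\mathcal J)$. Let $S_k(h)$ and $R_k(h)$ be the sums of $\mathfrak S$ and $\mathfrak S_0$ over ordered $k$-tuples of distinct elements of $[h]=\{1,\dots,h\}$. Put
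$$A_k(h)=\sum_{j=0}^k\binom kj(-h)^{k-j}S_j(h),\qquad \ell=\ell(h)=\log h+\gamma+\log2\pi-1 .$$
Then $A_0=1$ and $A_1=0$. Define $E(h)$ by $A_2(h)=-h\ell+E(h)$. Finally, put
$$P(m)=\frac1N\#\{n\le N:\pi(n+H)-\pi(n)=m\},\qquad p_m(u)=\frac{e^{-u}u^m}{m!}.$$
The Charlier polynomials are $C_k(m;u)=\sum_j\binom kj(-u)^{k-j}(m)_j$, where $(m)_j$ is the falling factorial. They satisfy $u^kp_m^{(k)}(u)=C_k(m;u)p_m(u)$.

### Previous results

Gallagher [Ga] deduced the Poisson law from the Hardy–Littlewood conjecture. Freiberg [F] assumes the following form of it.

**(HL)** For all fixed $U,\varepsilon>0$, uniformly for $H\le U\log N$ and $\mathcal D\subseteq[H]$ with $2\le|\mathcal D|\le\log H$, the number of $n\le N$ with $n+\mathcal D$ consisting of primes is $\mathfrak S(\mathcal D)\int_2^N(\log t)^{-|\mathcal D|}dt+O(N^{1/2+\varepsilon})$.

For fixed $m$, $H\asymp\log N$ and $\lambda=H/(\log N-1)$, he proves
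$$P(m)=p_m(\lambda)\Big(1-\frac{\ell(H)}{2H}C_2(m;\lambda)\Big)+o(1/H).\tag{1}$$
His method gives the error $O(H^{-3/2+\varepsilon})$, and he leaves the next correction open. Jha [J] gives conditional first-order asymptotics for slowly growing $\lambda$, including far into the tails.

The following is known about the singular series sums.

- Goldston [Go] proved $E(h)\ll h^{1/2+\varepsilon}$, which Vaughan [V] slightly sharpened. Goldston and Suriajaya [GS] proved $E(h)=\Omega_\pm(h^{1/4})$.
- Montgomery and Soundararajan [MS] evaluated $R_k$ for even $k$, with a power saving.
- For odd $k\ge3$, Lemke Oliver and Soundararajan [LS] and Kuperberg [K] conjectured that $|R_k|\asymp h^{(k-1)/2}(\log h)^{(k+1)/2}$. Bloom and Kuperberg [BK] proved $R_k\ll h^{(k-1)/2}(\log h)^{O(1)}$.
- De la Bretèche [B] gave a leading-order asymptotic for $R_3$ and conjectured one for every odd $k$.

### New results

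Put $K=\lceil (H/\log N)\log H/\sqrt{\log\log H}\,\rceil$ and
$$T_k=\frac1N\sum_{n\le N}\binom{\pi(n+H)-\pi(n)}k,\qquad \mathcal E=\sum_{k=1}^K2^k\Big|T_k-\frac{S_k(H)}{k!\,N}\int_2^N\frac{dt}{(\log t)^k}\Big|.$$

**Theorem 1.** Fix an integer $J\ge0$, and fix $V>0$ and $0<\varepsilon<1$. For large $N$ and integers $V\log N\le H\le(\log N)^{2-\varepsilon}$,
$$\sum_{m\ge0}\Big|P(m)-\frac1N\int_2^N\sum_{k=0}^{2J}\frac{A_k(H)}{k!(\log t)^k}\,p_m^{(k)}\Big(\frac H{\log t}\Big)dt\Big|\ll\Big(\frac{\log H}{\log N}\Big)^{J+1}+\mathcal E .$$
If (HL) holds and $H\asymp\log N$, the left side is $\asymp(\log H/\log N)^{J+1}$.

The inequality is unconditional. Suppose the Hardy–Littlewood conjecture holds with a uniform power saving for subsets of $[H]$ of sizes $2,\dots,K$. Then $\mathcal E\ll_A(\log N)^{-A}$ for every $A$, because $(2H)^K=N^{o(1)}$ and the prime number theorem handles $k=1$. For $H\asymp\log N$ we have $K\le\log H$, so (HL) suffices.

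Define $\gamma_1$ by $\zeta(1+w)=w^{-1}+\gamma-\gamma_1w+\cdots$, and put
$$C_*=\frac94-\frac{\pi^2}{16}-\frac32\Big(\gamma^2+2\gamma_1+\sum_p\frac{(\log p)^2}{(p-1)^2}\Big)\approx-0.727 .$$

**Corollary 2.** Assume (HL) and $H\asymp\log N$. With $\lambda=H/(\log N-1)$, $\ell=\ell(H)$ and $C_k=C_k(m;\lambda)$,
$$\begin{aligned}P(m)=p_m(\lambda)\Big\{1&-\frac{\ell}{2H}C_2+\frac{E(H)}{2H^2}C_2\\&+\frac1{H^2}\Big[\lambda^2\Big(C_1+\frac{C_2}2\Big)+\Big(\frac{3\ell^2}8+\frac{C_*}6\Big)C_3+\frac{\ell^2}8C_4\Big]\Big\}+r_m,\end{aligned}$$
where $\sum_{m\ge0}|r_m|\ll H^{-2}e^{-c\sqrt{\log H}}$ for an absolute $c>0$. Moreover, if $\lambda_0>0$, $(m-\lambda_0)^2\ne m$ and $N=\lfloor e^{1+H/\lambda_0}\rfloor$, then the error in (1) is $\Omega_\pm(H^{-7/4})$.

These results rest on two unconditional theorems.

**Theorem 3.** We have $A_3(h)=h(\frac94\ell^2+C_*)+O(he^{-c\sqrt{\log h}})$. Equivalently,
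$$R_3(h)=h\big(\tfrac94\ell^2-6\ell+4+C_*\big)+O(he^{-c\sqrt{\log h}}).$$

**Theorem 4.** For every $r\ge2$ there is $\delta>0$ such that
$$R_{2r+1}=\binom{2r+1}3(2r-3)!!\,R_3R_2^{r-1}+O(h^{r-\delta}),\qquad R_{2r}=(2r-1)!!\,R_2^r+O(h^{r-\delta}).$$
The same holds with $A$ in place of $R$. In particular, for every $r\ge1$,
$$R_{2r+1}(h)\sim(-1)^{r-1}\frac{3\,(2r+1)!}{2^{r+2}(r-1)!}\,h^r(\log h)^{r+1}.\tag{2}$$

The even case is due to [MS]. The odd case is new.

**Remark on the constant.** As quoted in [BK, §1.2], de la Bretèche's asymptotic for $R_3$ has constant $9/2$, and his conjectured constants are twice those in (2). We obtain $9/4$ and have not traced the discrepancy. As a numerical check, $R_3(h)\approx396,\ 593,\ 857$ for $h=20,\ 25,\ 30$. Our main term gives $412,\ 595,\ 797$, while $\frac92h\log^2h$ gives $808,\ 1166,\ 1562$.

Auxiliary notation is local to each section.

## 2. The finite sieve

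We use the random sieve of Banks, Ford and Tao [BFT], as in [F]. Let $y\ge h^3$, $\mathcal P=\prod_{p\le y}p$ and $M=\mathcal P/\varphi(\mathcal P)\asymp\log y$. For $a$ uniform modulo $\mathcal P$, put
$$Y=\#\{n\in[h]:(n+a,\mathcal P)=1\},\qquad b=\mathbb EY=h/M.$$
Then $S_k^y:=M^k\,\mathbb E(Y)_k$ is the sum $S_k$ with Euler products truncated at $y$. Define $A_k^y$ and $R_k^y$ correspondingly. For an absolute constant $c_0$, uniformly in $k$,
$$0\le S_k\le S_k^y\le(c_0h)^k,\qquad S_k^y-S_k\ll k^2(c_0h)^k/y.\tag{3}$$
For $y=h^3$ this is [F, Lemmas 6.3–6.5]. It follows for larger $y$ because, for $k\le h$, each further Euler factor $(1-k/p)(1-1/p)^{-k}$ is at most $1$ and equals $1+O(k^2/p^2)$.

We also use the theorem of Montgomery and Vaughan [MV] that, for fixed $r$ and uniformly in $h$ and $y$,
$$\mathbb E(Y-b)^{2r}\ll b^r+b.\tag{4}$$

## 3. Higher cumulants

**Proposition 5.** Fix $k\ge4$ and $A\ge3$, and let $y=h^A$. The $k$th cumulant of $Y$ satisfies $\kappa_k(Y)\ll h^{\lfloor k/2\rfloor-\delta}$ for some $\delta>0$.

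### 3.1. Decomposition

Let $c_q$ be the Ramanujan sum and put $\xi_q=\mu(q)c_q/\varphi(q)$. For squarefree $q>1$, the function $\xi_q$ has mean zero, satisfies $|\xi_q|\le1$, and
$$\mathbb E\,\xi_q(n+a)\xi_q(n'+a)=c_q(n-n')/\varphi(q)^2 .$$
Expanding $\prod_{p\le y}(1+\xi_p)$ gives
$$MY-h=\sum_{1<q\mid\mathcal P}X_q,\qquad X_q(a)=\sum_{n\in[h]}\xi_q(n+a).$$
Hence $M^k\kappa_k(Y)$ is the sum over $q_1,\dots,q_k$ of the joint cumulants
$$\kappa(X_{q_1},\dots,X_{q_k})=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\;\mathbb E\prod_iX_{q_i}(a_{\pi(i)}).\tag{5}$$
Here $\pi$ runs over partitions of $[k]$, $\pi(i)$ is the block containing $i$, and each block has its own independent copy of $a$.

As in [BK], write $q_i=\prod_{I\ni i}q_I$ with pairwise coprime $q_I$, indexed by nonempty $I\subseteq[k]$. Every term of (5) vanishes if some $q_{\{i\}}>1$. So only the $\nu=2^k-k-1$ sets with $|I|\ge2$ matter.

We remove the coprimality conditions by a standard colouring device. Give each prime an independent uniform colour $I$. The probability that, for every $I$, all primes of $q_I$ have colour $I$ is $\prod_I\nu^{-\omega(q_I)}$. It therefore suffices to prove our bound uniformly for each fixed colouring, where $q_I$ runs over products of primes of colour $I$ with weight $\nu^{\omega(q_I)}$.

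Split the range of each $q_I$ into the pieces $Q_I\le q_I<\min(2Q_I,h)$, with $Q_I<h$ a power of $2$, and one last piece $q_I\ge h$, for which we set $Q_I=h$. This gives $O((\log h)^\nu)$ *boxes*. To each box attach the vector $x$ with $x_I=\log Q_I/\log h\in[0,1]$. Since $q_i>1$, we keep only boxes in which every $i$ lies in some $I$ with $x_I>0$.

Fix a colouring, a box and $\pi$. Let $\Omega_I$ be the set of pairs $(q_I,\mathbf a_I)$ with $q_I$ allowed and $\mathbf a_I\in(\mathbb Z/q_I)^{|\pi|}$. Give each pair mass $\nu^{\omega(q_I)}q_I^{-|\pi|}$. The corresponding contribution is a constant times
$$\int_{\prod\Omega_I}\prod_{i=1}^kF_i,\qquad F_i=\sum_{n\in[h]}\prod_{I\ni i}\xi_{q_I}(n+a_{I,\pi(i)}).\tag{6}$$

For $1\le Q\le h$ we have
$$\sum_{|n|\le h}\ \sum_{q\mid\mathcal P,\ q\ge Q}\frac{\nu^{\omega(q)}|c_q(n)|}{\varphi(q)^2}\ll\frac{h^{1+\varepsilon}}Q.\tag{7}$$
Indeed, $n=0$ contributes $O((\log y)^\nu)$, and $\sum_{1\le n\le h}|c_q(n)|\le\sum_{1\le n\le h}(q,n)\le h\tau(q)$.

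### 3.2. A bound for each ordering

Put $d_i=\sum_{I\ni i}x_I$ and $N_i=h^{\min(1,d_i)}$.

**Lemma 6.** Divide the sets containing $i$ into three classes $\mathcal A,\mathcal B,\mathcal C$, possibly empty. Write $Q_{\mathcal A}=\prod_{I\in\mathcal A}Q_I$, and similarly for $\mathcal B$ and $\mathcal C$. For any fixed values of the $\mathcal C$-variables, the operator $L^2(\prod_{\mathcal A}\Omega_I)\to L^2(\prod_{\mathcal B}\Omega_I)$ with kernel $F_i$ has norm
$$\ll h^\varepsilon\Big(1+\frac{(N_i/Q_{\mathcal C})^{1/2}}{\min(Q_{\mathcal A},Q_{\mathcal B})}\Big).$$

*Proof.* Write $F_i=\sum_{n\in[h]}\xi_r(n+a')\,u_n\otimes v_n$. Here $r=\prod_{\mathcal C}q_I\ge Q_{\mathcal C}$, and $u_n,v_n$ are the products over $\mathcal A,\mathcal B$.

We first shorten the sum when $d_i<1$. In that case $1<q_i<Z:=2^\nu N_i$, so the summand is a combination of characters $e(\alpha n)$ with $\|\alpha\|>1/Z$. Choose a Schwartz function $\Phi$ with $\hat\Phi(0)=1$ and $\hat\Phi$ supported in $(-1,1)$, and put $\phi(n)=Z^{-1}\Phi(n/Z)$. By Poisson summation we may replace the weight $1_{[h]}$ by
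$$1_{[h]}-1_{[h]}*\phi\ll(1+|n|/Z)^{-2}+(1+|n-h|/Z)^{-2}.$$
So in all cases it suffices to treat a sum with bounded weights over an interval of length $N_i$.

Next expand $\xi_r(n+a')=\sum_{d\mid r}\pm\frac d{\varphi(r)}1_{d\mid n+a'}$. For $n$ in our interval and in one class modulo $d$,
$$\Big\|\sum_nz_nu_n\Big\|^2=\sum_q\frac{\nu^{\omega(q)}}{\varphi(q)^2}\sum_{\substack{j\bmod q\\(j,q)=1}}\Big|\sum_nz_ne(jn/q)\Big|^2\ll h^\varepsilon\Big(1+\frac{N_i}{dQ_{\mathcal A}^2}\Big)\sum_n|z_n|^2 .$$
Here $q=\prod_{\mathcal A}q_I$ runs over distinct divisors of $\mathcal P$ that are at least $Q_{\mathcal A}$ and coprime to $d$. For $q<h$ we used the large sieve on dyadic ranges. For $q\ge h$ we used Schur's test and (7).

The analogous bound holds for $v_n$. The operator norm is therefore
$$\ll h^\varepsilon\sum_{d\mid r}\frac1{\varphi(r)}\Big(d+\frac{\sqrt{dN_i}}{\min(Q_{\mathcal A},Q_{\mathcal B})}+\frac{N_i}{Q_{\mathcal A}Q_{\mathcal B}}\Big).$$
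The lemma follows from $\sigma(r)/\varphi(r)\ll\log^2y$, $\tau(r)/\varphi(r)\ll r^{-1+\varepsilon}$ and $N_i\le Q_{\mathcal A}Q_{\mathcal B}Q_{\mathcal C}$. ∎

Choose any linear ordering of $[k]$. Define the *balance* $b_i$ and the *gain* $g_i$ by
$$b_i=\sum_{I:\ i\text{ first in }I}x_I-\sum_{I:\ i\text{ last in }I}x_I,\qquad g_i=\min\big(1,\ \max(1,d_i)-|b_i|\big)\in[0,1].$$
In Lemma 6 let $\mathcal A$ consist of the sets in which $i$ is last, and $\mathcal B$ of those in which $i$ is first. Then $Q_{\mathcal C}\min(Q_{\mathcal A},Q_{\mathcal B})^2=h^{d_i-|b_i|}$, so the norm is $O(h^{(1-g_i)/2+\varepsilon})$.

Evaluate (6) by multiplying in the $F_i$ in the chosen order, integrating out $\Omega_I$ when the last element of $I$ is reached. After each step we have a function of the $\Omega_I$ that have been started but not finished. Step $i$ applies the operator of Lemma 6 with the remaining variables fixed, so it multiplies the $L^2$ norm by at most the bound above. Hence
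$$\text{the contribution of a box is}\ \ll h^{(k-\sum_ig_i)/2+\varepsilon}\quad\text{for every ordering.}\tag{8}$$

### 3.3. Choosing the ordering

Given any $x\in[0,1]^\nu$, let $G$ be the graph on $[k]$ in which two vertices are adjacent if they lie in a common $I$ with $x_I>0$. A *unit pair* is a component $\{i,j\}$ with $x_{\{i,j\}}=1$. We call $G$ a *unit star* if it is a star and all its edges have weight $1$.

**Lemma 7.** Let $k\ge4$, and suppose that $G$ has no unit pair and is not a unit star. Then some ordering has $\sum g_i>0$. If $k$ is odd, some ordering has $\sum g_i>1$.

*Proof.* We have $g_i>0$ if $d_i<1$, or if $i$ has both an earlier and a later neighbour. So every component has an ordering with positive total gain. This proves the first assertion.

*Claim.* Take a component of odd size, and a chain of adjacent transpositions leading from one of its orderings to the reverse ordering. Then some ordering in the chain has $\sum g_i>1$ or has some $g_i=1$.

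Suppose not. Then $g_i=\max(1,d_i)-|b_i|<1$ throughout, so no $b_i$ vanishes. Reversal negates all the $b_i$. As the size is odd, the number of positive $b_i$ changes at some step.

This step swaps two vertices $u,v$ and changes only $b_u$ and $b_v$. Since $\sum b_i=0$, they change by opposite amounts $\pm\Delta$. Exactly one of them, say $b_u$, changes sign. Using primes for values after the swap, we have $|b_u|+|b_u'|=\Delta$ and $|g_v-g_v'|=\Delta$. Hence
$$(g_u+g_v)+(g_u'+g_v')\ge(2-\Delta)+\Delta+2\min(g_v,g_v').$$
Both brackets on the left are at most $1$. So both equal $1$ and $\min(g_v,g_v')=0$. This forces $g_u=1$ or $g_u'=1$, a contradiction. The claim is proved.

Now let $k$ be odd. There are three cases.

*$G$ is disconnected.* By the claim, an odd component can be given total gain at least $1$. Another component adds a positive gain.

*$G$ is connected and contains a path $v_1v_2v_3v_4v_5$.* Start with an ordering that begins $v_1,\dots,v_5$. Move $v_2,v_3,v_4,v_5$ to the front in turn. Then complete the reversal without changing the relative order of the $v_j$. The four edges of the path are reversed one after another, so at every stage at least two of $v_2,v_3,v_4$ lie between their neighbours on the path. Thus two gains are always positive, and the claim gives an ordering with $\sum g_i>1$.

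*$G$ is connected and has no path on five vertices.* Since $k\ge5$, there is no cycle of length at least $4$. So $G$ is either a tree of diameter at most $3$ or a triangle with leaves attached at one vertex. In both cases some vertex $v$ carries two leaves, with edge weights $0<x_1\le x_2$. Put one leaf first and the other last. These three vertices gain at least
$$(1-x_1)+(1-x_2)+\min(1,2x_1),$$
which exceeds $1$ unless $x_1=x_2=1$. In that case $g_v=1$ however the remaining vertices are ordered. Since $G$ is not a unit star, some $i\ne v$ has $d_i<1$ or has two neighbours, and we can arrange $g_i>0$. ∎

### 3.4. Proof of Proposition 5

By compactness, it suffices to find for each $x^0\in[0,1]^\nu$ numbers $\eta,\delta>0$ such that every box with $\|x-x^0\|_\infty<\eta$ contributes $O(h^{\lfloor k/2\rfloor-\delta})$. The gains are continuous in $x$, so (8) and Lemma 7 leave only two cases.

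*$x^0$ gives a unit star with centre $v$.* The moduli other than the $q_{\{v,i\}}$ have total weight $h^{O(\eta)}$, and we bound their factors $\xi$ by $1$. Integration over $\Omega_{\{v,i\}}$ gives either $0$ or $f_i(n_i-n_v)$, where
$$f_i(n)=\sum_{q=q_{\{v,i\}}}\nu^{\omega(q)}c_q(n)/\varphi(q)^2 .$$
By (7), $\sum_{|n|\le h}|f_i(n)|\ll h^{2\eta}$. The box contributes $O(h^{1+O(\eta)})$, which suffices.

*$x^0$ has a unit pair, say $\{1,2\}$.* Fix the $q_I$ for which $I\ne\{1,2\}$ meets $\{1,2\}$. These choices have total weight $h^{O(\eta)}$, and their product $r$ is at most $h^{O(\eta)}$.

Partitions that separate $1$ and $2$ contribute zero to (5). So summing (5) over $q_{\{1,2\}}$ gives $\kappa(Z,X_{q_3},\dots,X_{q_k})$, where
$$Z(a)=\sum_{a<n_1,n_2\le a+h}\xi_{r_1}(n_1)\xi_{r_2}(n_2)f(n_1-n_2).$$
Here $r_1,r_2\mid r$, and $\sum_{|n|\le h}|f(n)|\ll h^{2\eta}$ as before. The function $Z$ has period $r$, and $Z(a+1)-Z(a)\ll h^{2\eta}$. Hence $Z-Z(0)\ll h^{O(\eta)}$.

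Subtracting the constant $Z(0)$ does not change the joint cumulant. Expand the cumulant over partitions again, and fix all residues modulo $r$. Apply the argument for (8) to the vertices $3,\dots,k$, placing the fixed variables in class $\mathcal C$. Each vertex costs $O(h^{1/2+\varepsilon})$. The box therefore contributes $O(h^{k/2-1+O(\eta)})$, which suffices. ∎

## 4. Proof of Theorem 3

The two forms of the theorem are equivalent because $R_3=A_3+6A_2+4h$. We use Poisson summation to turn $A_3$ into a sum of divisor-type functions over $a+b=c$, which can be evaluated by counting lattice points.

### 4.1. A dual formula

For each prime $p$ write $t=1/(p-1)$ and $\theta=p^{-w}$, where $w$ is a small complex number. For a $k$-tuple $\mathbf n$, possibly with repetitions, that occupies $\nu_p$ classes modulo $p$, put
$$\mathfrak S_w(\mathbf n)=\prod_p\Big(1-\theta+\theta\,\frac{1-\nu_p/p}{(1-1/p)^k}\Big).$$
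Define $S_{k,w}$ using $\mathfrak S_w$, and put $A_{3,w}=S_{3,w}-3hS_{2,w}+2h^3$. These involve only distinct entries, so they are holomorphic near $w=0$.

Let $\Re w>0$. Expanding the local factor $\mathbb E\prod_i(1+\xi_p(n_i+a))$ in characters gives the absolutely convergent series
$$\mathfrak S_w(\mathbf n)=\sum_{\substack{\alpha\in(\mathbb Q/\mathbb Z)^3\\ \sum\alpha_i=0}}\rho(\alpha)e(\alpha\cdot\mathbf n),\qquad\rho(\alpha)=Q^{-w}\prod_i\frac{\mu(q_i)}{\varphi(q_i)}.$$
Here $q_i$ is the denominator of $\alpha_i$, and $Q=\operatorname{lcm}(q_1,q_2,q_3)$. Poisson summation in the variables $n_1-n_3$ and $n_2-n_3$ gives
$$\sum_{\mathbf n\in[h]^3}\mathfrak S_w(\mathbf n)=\sum_{\substack{\beta\in\mathbb Q^3\\ \sum\beta_i=0}}\rho(\beta)\prod_i\frac{\sin\pi h\beta_i}{\pi\beta_i}.$$
Let $V(h)$ be the part of the right side with all $\beta_i\ne0$. The remaining part is $h^3+3h(S_{2,w}+hM_w-h^2)$, where $M_w=\prod_p(1+\theta t)$.

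Similarly, $\mathfrak S_w(0,0,n)=\prod_p(1+\theta t+\theta pt^3c_p(n))$. So the triples with $n_1=n_2$ contribute $h^2M_w+U(h)$, where
$$U(h)=\sum_{\beta\in\mathbb Q^\times}\mu^2(q)\prod_{p\mid q}\theta pt^3\prod_{p\nmid q}(1+\theta t)\cdot\Big(\frac{\sin\pi h\beta}{\pi\beta}\Big)^2$$
and $q$ is the denominator of $\beta$. Removing the diagonals by inclusion–exclusion gives
$$A_{3,w}=V(h)-3U(h)+2h\prod_p\big(1+\theta(2t+t^2)\big).\tag{9}$$

The series $U$ and $V$ are continuous functions of real $h>0$. Put
$$s=u-w,\qquad g(s)=\frac{(2\pi)^s\Gamma(1-s)}{1+s},$$
and suppose for now that $0<\Re u<\Re w$. Termwise integration gives
$$\tilde U:=\int_0^\infty U(x)x^{-s-2}dx=g(s)\frac{\sin(\pi s/2)}{\pi s/2}\,\zeta(1-s)\prod_p\big(1+\theta t+\theta pt^3(p^{1-s}-1)\big).\tag{10}$$
The product is $\zeta(1+w)\zeta(1+u)$ times a product that converges absolutely when $|w|$ and $|\Re u|$ are small.

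In $V$, one of the $\beta_i$ has the opposite sign to the other two. Up to six symmetries, $\beta=(r/Q)(a,b,-c)$ with positive integers satisfying $(a,b)=(r,Q)=1$ and $c=a+b$. A prime $p\mid Q$ contributes $\theta t^2$ to $\rho$ if $p\mid abc$, and $-\theta t^3$ otherwise. Using
$$4\sin A\sin B\sin(A+B)=\sin2A+\sin2B-\sin(2A+2B)$$
and the Mellin transform of the sine, and then summing over $r$ and $Q$, we find
$$\tilde V:=\int_0^\infty V(x)x^{-s-2}dx=g(s)\frac{3\cos(\pi s/2)}{\pi^2s}\,\frac{\zeta(2-s)}{\zeta(1+u)}\,D(u,w),\tag{11}$$
where
$$D(u,w)=\sum_{a,b\ge1}k_s(a,b)f(a,b,c),\qquad k_s(a,b)=\frac{c^{s+1}-a^{s+1}-b^{s+1}}{abc}.$$
Here $f(\mathbf m)=\prod_pf_p(\mathbf m)$, and with $z_p=\theta t^2(p^{2-s}-1)$,
$$(1-p^{-1-u})f_p(\mathbf m)=\begin{cases}1-tz_p&\text{if $p$ divides no }m_i,\\1+z_p&\text{if $p$ divides exactly one }m_i,\\0&\text{otherwise.}\end{cases}$$
To justify the interchanges, bound the product of sines by $\min(1,\pi xr\min(a,b)/Q)$. The resulting sum over $r,Q$ converges and is $O(c^\varepsilon)$, and $\sum c^\varepsilon\min(a,b)^{1+\Re s}/(abc)$ converges for small $\varepsilon$ because $\Re s<0$.

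### 4.2. Continuation of $D$

Write $\mathbf m=(a,b,a+b)$. For $J\subseteq\{1,2,3\}$ with $|J|=j$, define
$$I_J=\int_0^1k_s(a,1-a)\prod_{i\in J}m_i^{-u}\,da,\qquad Z_J=\prod_p\int_{\mathbb Z_p^2}f_p(\mathbf m)\prod_{i\in J}|m_i|_p^{-u}\,da\,db,$$
where $b=1-a$ in $I_J$. The product $Z_J$ is interpreted by extracting the factor $\zeta(1+u)^{3-j}\zeta(1-u)^j$. The proof below shows that what remains converges absolutely.

**Lemma 8.** For some $\delta>0$, the function
$$D(u,w)-\sum_J\frac{Z_JI_J}{|J|u-s}$$
extends holomorphically to $|\Re u|<\delta$, $|w|<\delta$, and is $O((1+|u|)^{1/4})$ there. The same bound holds for each $Z_JI_J$ when $|u|\gg1$. For $w\neq0$, the sum over $J$ has no pole at $u=0$.

*Proof.* For $X=1,2,4,\dots$, let $D_X$ be the part of $D$ with $X<c\le2X$. Let $M_X$ be the integral of $k_s\sum_JZ_J\prod_{i\in J}m_i^{-u}$ over the same region of real $a,b>0$. We first assume $|u|\ge\delta/2$.

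*Step 1: trivial bounds.* For $a\le b$ we have
$$k_s(a,b)\ll c^{\Re s-2}(c/a)^{|\Re s|}\min(c/a,\,1+|s|).$$
The minimum is at most $(c/a)^{9/10}(1+|s|)^{1/10}$. Also $f\ll X^{O(\delta)}$, and $Z_J\ll(1+|u|)^{O(\delta)}$ by the convexity bound for $\zeta$. This gives the bound for $Z_JI_J$, and
$$D_X,\ M_X\ll(1+|u|)^{1/10+O(\delta)}X^{O(\delta)}.\tag{12}$$
The range $\min(a,b)\le X^{19/20}$ contributes at most $X^{-1/200}$ times this bound. Discard it, and call the remaining convex region $\mathcal R$.

*Step 2: reduction to divisor functions.* Write
$$f(\mathbf m)=\sum_{k_i\mid m_i}\eta(\mathbf k)\prod_i\sigma_{-u}(m_i/k_i),\qquad\eta=\prod_p\eta_p.$$
The generating function of $\eta_p$, indexed by exponent vectors $\mathbf v$, is that of $f_p$ multiplied by $\prod_i(1-X_i)(1-p^{-u}X_i)$. It has degree at most $2$ in each $X_i$. Since $z_p=p^{-u}(1+O(1/p))$,
$$\eta_p(\mathbf 0)=1+O(p^{-2+2\delta}),\qquad\eta_p(\mathbf v)\ll p^{-1+2\delta}\ \text{ if }|\mathbf v|=1,\qquad\eta_p(\mathbf v)\ll p^{4\delta}\ \text{ always}.\tag{13}$$
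Put $\varrho(n)=\prod_{p^2\mid n}p$. By (13),
$$\sum_{k_i\mid m_i}|\eta(\mathbf k)|(k_1k_2k_3)^{1/30}\ll X^\varepsilon\varrho(abc)^{1/4}\le X^\varepsilon\big((a,b)+\varrho(a)+\varrho(b)+\varrho(c)\big).$$
The last bracket has mean $O(\log2X)$ over $a,b\le2X$. So the terms with $k_1k_2k_3>X^{1/20}$ contribute $O((1+|u|)X^{-1/600+O(\delta)})$.

Fix a smooth function $W$ that vanishes on $[2,\infty)$ and satisfies $W(x)+W(1/x)=1$. Pairing each divisor $d$ with $n/d$ gives
$$\sigma_{-u}(n)=n^{-u/2}\sum_{d\mid n}W_u(d/\sqrt n),\qquad W_u(x)=(x^u+x^{-u})W(x).$$

*Step 3: lattice points.* For fixed $\mathbf k$ and $\mathbf d$, with $d_i\ll\sqrt X$, we now sum a smooth weight $\phi$ over the points of $\mathcal R$ in the lattice
$$\Lambda=\{(a,b)\in\mathbb Z^2:k_id_i\mid m_i\ \text{for }i=1,2,3\}.$$
On $\mathcal R$ we have $|\phi|+X|\nabla\phi|\ll(1+|u|)X^{-2+1/10+O(\delta)}$. The sum equals $(\det\Lambda)^{-1}\int_{\mathcal R}\phi$ with an error of at most this bound times $O(1+X/\lambda_1)$, where $\lambda_1$ is the length of a shortest nonzero vector of $\Lambda$.

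We average over shortest vectors, as in Daniel [D]. We have $\lambda_1\ll\sqrt{\det\Lambda}\ll X^{3/4+1/40}$. A given vector of this size lies in $\Lambda$ for $O(X^\varepsilon)$ triples $\mathbf d$ if all $m_i\ne0$, and for $O(X^{1/2+\varepsilon})$ triples if one $m_i$ vanishes. Hence
$$\sum_{\mathbf d}(1+X/\lambda_1)\ll X^{7/4+1/40+\varepsilon}.$$
Summing over $k_1k_2k_3\le X^{1/20}$, the total error is $O((1+|u|)X^{-3/40+O(\delta)})$.

*Step 4: the main term.* Put
$$Z(\mathbf z)=\sum_{\mathbf k,\mathbf d}\frac{\eta(\mathbf k)}{\det\Lambda}\prod_ik_i^{(u-z_i)/2}d_i^{-z_i}.$$
If $p^{v_i}\,\|\,k_id_i$, the $p$-part of $\det\Lambda$ is $p^{|\mathbf v|-\min v_i}$. This is at least $p^{\max(2,\,2|\mathbf v|/3)}$ when $|\mathbf v|\ge2$. So by (13), for $|\Re z_i|\le1/30$ the Euler factor of $Z$ is
$$1+\sum_ip^{-1-z_i}+O(p^{-3/2}).$$
Thus $Z(\mathbf z)/\prod_i\zeta(1+z_i)$ is holomorphic and bounded there. The same estimate holds with absolute values and an extra weight $(k_1k_2k_3)^{1/30}$. We may therefore restore the large $\mathbf k$ in the main term, at a cost of $O((1+|u|)X^{-1/600+O(\delta)})$.

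By Mellin inversion, the main term is then the integral over $\mathcal R$ of $k_s$ times
$$\frac1{(2\pi i)^3}\iiint_{\Re z_i=2\delta}Z(\mathbf z)\prod_i\big(\tilde W(z_i+u)+\tilde W(z_i-u)\big)m_i^{(z_i-u)/2}\,d\mathbf z .$$
The Mellin transform $\tilde W$ is odd and decays rapidly on vertical lines. Its only pole is a simple pole at $0$ with residue $1$. Oddness cancels the poles of $\zeta(1+z_i)$.

Move each line to $\Re z_i=-1/30$. We meet only the poles $z_i=\pm u$. The residue with $z_i=-u$ exactly for $i\in J$ is $Z_J\prod_{i\in J}m_i^{-u}$. This is seen by comparing Euler factors and using $k^u\sigma_u(m/k)=m^u\sigma_{-u}(m/k)$. Every term in which a line integral remains saves a factor $(\min m_i)^{-1/60}$ and grows at most polynomially in $|u|$.

*Step 5: conclusion.* We have shown that, for an absolute constant $B\ge1$,
$$D_X-M_X\ll(1+|u|)^BX^{-1/600+O(\delta)}.$$
Take the geometric mean of this bound, with weight $1/(10B)$, and (12). For small $\delta$ we get $D_X-M_X\ll(1+|u|)^{1/4}X^{-\delta}$.

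For $|u|<\delta$, the sum of the eight residues is an integral over the circles $|z_i|=2\delta$. So $M_X$ is holomorphic at $u=0$, and the bound extends to $|u|\le\delta/2$ by the maximum principle.

Now sum over $X$. By homogeneity, $\sum_XM_X=\sum_JZ_JI_J/(|J|u-s)$. When $\Re w>0$, this series converges locally uniformly near $u=0$, so there is no pole at $u=0$. The same follows for all $w\ne0$ by analytic continuation of the Laurent coefficients. ∎

### 4.3. Shifting the contour

Let $\mathcal C$ be the curve $\Re u=-c_1/\log(3+|\Im u|)$, with $c_1$ small. By the classical zero-free region, $1/\zeta(1+u)\ll\log(3+|u|)$ on and to the right of $\mathcal C$. By Stirling's formula and Lemma 8, $\tilde U$ and $\tilde V$ are $O(|w|^{-1}|u|^{-9/8})$ on $\mathcal C$, and also for large $|\Im u|$ between $\mathcal C$ and the original line.

Apply Mellin inversion to $V-3U$ and move the line to $\mathcal C$. We cross the pole $u=0$ of $\tilde U$, and the poles $u=-w$ (from $|J|=2$) and $u=-w/2$ (from $|J|=3$) of $\tilde V$. Call the three residues $\mathcal T_1,\mathcal T_2,\mathcal T_3$, and let $\mathcal T_0$ be the last term of (9). Then
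$$A_{3,w}=\sum_{j=0}^3\mathcal T_j+\frac1{2\pi i}\int_{\mathcal C}(\tilde V-3\tilde U)h^{1+s}du .$$
By analytic continuation this holds for all small $w\ne0$. Average over the circle $|w|=1/\log h$. Splitting the integral at $|\Im u|=e^{\sqrt{\log h}}$ shows that it is $O(he^{-c\sqrt{\log h}})$. So, up to this error, $A_3(h)$ is the constant term of the Laurent series of $\sum_j\mathcal T_j$ at $w=0$.

### 4.4. The constant term

We claim that
$$\mathcal T_j=\epsilon_j\,h^{1+s}g(s)\,B_j\prod_pL_j\qquad\text{at }s=-\tau_jw,$$
with the following data. Each product is interpreted by extracting the listed zeta factor.

| $j$ | $\epsilon_j$ | $\tau_j$ | $B_j$, up to $O(w^3)$ | zeta factor |
|---|---|---|---|---|
| 0 | $2$ | $0$ | $1$ | $\zeta(1+w)^2$ |
| 1 | $-3$ | $1$ | $1-\pi^2w^2/24$ | $\zeta(1+w)^2$ |
| 2 | $3$ | $2$ | $1-\pi^2w^2/3$ | $\zeta(1+w)^2$ |
| 3 | $1/2$ | $3/2$ | $1-7\pi^2w^2/32$ | $\zeta(1+w/2)^3/\zeta(1-w/2)$ |

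*The factors $B_j$.* By (10), $B_1=\sin(\pi s/2)/(\pi s/2)$. For $j=2,3$ the pole is at $s=ju$. Put $G=\Gamma(1-u)\Gamma(1+2u)/\Gamma(1+u)$. The beta integral gives, at $s=2u$,
$$I_{\{1,2\}}=\frac{2\pi}{\sin\pi u}-\frac{2G\cos\pi u}u,\qquad I_{\{1,3\}}=I_{\{2,3\}}=\frac Gu-\pi\cot\pi u,$$
and, at $s=3u$, $I_{\{1,2,3\}}=2G(1-\cos\pi u)/u$. Since $G=1+\pi^2u^2/3+O(u^3)$,
$$\sum_{|J|=2}I_J=2\pi^2u\Big(1+\frac{\pi^2u^2}6+O(u^3)\Big),\qquad I_{\{1,2,3\}}=\pi^2u\Big(1+\frac{\pi^2u^2}4+O(u^3)\Big).$$
Inserting these in (11) gives the stated $\epsilon_j$ and $B_j$.

*The Euler factors.* By (9) and (10),
$$L_0=1+\theta(2t+t^2),\qquad L_1=\frac{p-1}{p-\theta}\big(1+\theta t+p(p-\theta)t^3\big).$$
In $\mathbb Z_p^2$, the set where $p\nmid abc$ has measure $(p-1)(p-2)/p^2$. The set where one specified $m_i$ has valuation $v\ge1$ and the others are units has measure $(1-1/p)^2p^{-v}$. Put $Y=p^u$ and $\psi=p(Y-1)/(p-Y)$. At $s=ju$, the Euler factor of $\zeta(2-s)Z_J/\zeta(1+u)$ is then
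$$L_j=\frac{(p-1)(p+1+j\psi)}{p^2-Y^j}+\frac{2p-1+j(p-1)\psi}{Y(p-1)^2}.$$
Here $Y=\theta$ for $j=2$ and $Y=\theta^{1/2}$ for $j=3$.

Write $\theta=e^x$, so that $x=-w\log p$. Expanding gives
$$L_j=(1+t)^2+(2t+t^2)x+\tfrac12n_jx^2+O(x^3),$$
where
$$n_0=2t+t^2,\quad n_1=2t+5t^2+2t^3,\quad n_2=2t+9t^2+4t^3,\quad n_3=\tfrac12(t+8t^2+3t^3).$$

*Combining the terms.* The linear terms of the $L_j$ do not depend on $j$. Neither do those of the normalized zeta factors or of their Euler factors. Also
$$h^sg(s)=\exp\Big(\ell s+\Big(\frac12+\frac{\pi^2}{12}\Big)s^2+O(s^3)\Big).$$
So for some constant $\kappa$ independent of $j$,
$$\mathcal T_j=\alpha_jhw^{-2}\exp\big((\kappa-\tau_j\ell)w+\beta_jw^2+O(w^3)\big),\qquad(\alpha_j)=(2,-3,3,-2).$$
We have $\sum\alpha_j=\sum\alpha_j\tau_j=0$, so the poles at $w=0$ cancel. Since $\sum\alpha_j\tau_j^2=9/2$, the constant term is $h(\frac94\ell^2+\sum\alpha_j\beta_j)$. There are three contributions to $\sum\alpha_j\beta_j$.

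- The factors $g$ and $B_j$ give $\frac92(\frac12+\frac{\pi^2}{12})+\pi^2(\frac18-1+\frac7{16})=\frac94-\frac{\pi^2}{16}$.
- We have $\log(w\zeta(1+w))=\gamma w-(\gamma_1+\frac{\gamma^2}2)w^2+\cdots$. So the zeta factors give $-(4-6+6-1)(\gamma_1+\frac{\gamma^2}2)=-\frac32(\gamma^2+2\gamma_1)$.
- The second $x$-derivative of $\sum\alpha_j\log L_j$ at $0$ is $\sum\alpha_jn_j/(1+t)^2=3t$. For the extracted Euler factors of the zeta functions it is $3t(1+t)$. So the convergent products give $-\frac32\sum_pt^2\log^2p$.

These add up to $C_*$, which proves Theorem 3. ∎

## 5. Proof of Theorem 4

Let $k\in\{2r,2r+1\}$ and $y=h^{k+1}$. By (3), truncating the Euler products changes $A_j$ and $R_j$ by $O(1/h)$ for $j\le k$. We have
$$\sum_jA_j^y\frac{z^j}{j!}=e^{-hz}\,\mathbb E(1+Mz)^Y=\exp\Big(-hz+\sum_{j\ge1}\frac{\kappa_j(Y)}{j!}\log^j(1+Mz)\Big)=:\exp\sum_{n\ge2}G_n\frac{z^n}{n!}.$$
Thus $G_n/M^n$ is $\kappa_n(Y)$ plus a fixed linear combination of lower cumulants.

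Now $G_2=A_2^y$ and $G_3=A_3^y$ are $O(h^{1+\varepsilon})$. Hence $\kappa_j(Y)\ll h^{1+\varepsilon}$ for $j\le3$. Proposition 5 then gives $G_n\ll h^{\lfloor n/2\rfloor-\delta}$ for $4\le n\le k$, with some $\delta>0$.

By the exponential formula, $A_k^y=\sum_\pi\prod_{B\in\pi}G_{|B|}$, summed over partitions of $[k]$ without singletons. A partition with a block of size at least $4$, or with two blocks of size $3$, contributes $O(h^{r-\delta'})$ for some $\delta'>0$. The remaining partitions consist of pairs and at most one triple. Counting them proves the theorem for $A_k$.

For $R_k$, the definition of $\mathfrak S_0$ gives
$$\log\sum_jR_j^y\frac{z^j}{j!}=h\log(1-z)+\frac{hz}{1-z}+\sum_{n\ge2}\frac{G_n}{n!}\Big(\frac z{1-z}\Big)^n .$$
This series has no linear term, and its coefficients obey the same bounds as the $G_n$. So the same argument applies. Finally, (2) follows from Theorem 3 and $R_2\sim-h\log h$. ∎

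## 6. The distribution of prime counts

Let $\|\cdot\|$ be the sum of the absolute values of the coefficients of a power series in $z$. This norm is submultiplicative. Put $w=z-1$ and $L=\log N$. Then $\sum_mp_m^{(k)}(u)z^m=w^ke^{uw}$. We call a quantity *negligible* if it is $O_A(L^{-A})$ for every $A$.

We use two elementary estimates. First, for integers $x\ge0$,
$$\Big\|z^x-\sum_{k<K}\binom xkw^k\Big\|=\Big\|w^K\sum_{0\le j\le x-K}\binom{x-1-j}{K-1}z^j\Big\|\le2^K\binom xK.\tag{14}$$
Second, let $F$ be the generating function of a Poisson or binomial law with variance $v$. Then
$$\|w^jF\|\ll_j(1+v)^{-j/2}.\tag{15}$$
For $j=1$, unimodality shows that the norm is twice the largest mass. For general $j$, factor $F$ into $j$ nearly equal factors.

### Proof of Theorem 1

Use the sieve of Section 2 with $h=H$ and $y=\exp(L^{1-\varepsilon/2})$. For $\sqrt N\le t\le N$, put $\theta=M/\log t$ and $u=\theta b=H/\log t$. Then
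$$\theta\asymp L^{-\varepsilon/2},\qquad b\gg L^{\varepsilon/2},\qquad u\gg1.$$

*Step 1: passing to the sieve.* By (14), $\sum_mP(m)z^m$ differs from $\sum_{k<K}T_kw^k$ by at most $2^KT_K$ in norm. In both of the last two expressions, replace $T_k$ by
$$\frac1N\int_{\sqrt N}^N\frac{S_k^y}{k!(\log t)^k}\,dt.$$
By (3), the cost is
$$O\big(\mathcal E+N^{-1/2}(3c_0H)^K+y^{-1}e^{O(H/L)}\big),$$
and the last two terms are negligible.

Now $\mathbb E(1+\theta w)^Y=\sum_kS_k^yw^k/(k!\log^kt)$ is a probability generating function, so (14) applies to it too. Both truncation errors are at most $(4ec_0H/(KL))^K$, which is negligible by the choice of $K$. Hence, up to $O(\mathcal E)$ and a negligible error in norm,
$$\sum_mP(m)z^m=\frac1N\int_{\sqrt N}^N\mathbb E(1+\theta w)^Y\,dt.\tag{16}$$

*Step 2: the expansion.* For $0\le\tau\le\theta$, put $\Phi(\tau)=e^{(\theta-\tau)bw}(1+\tau w)^Y$. Leibniz's rule gives
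$$\Phi^{(n)}(\tau)=w^ne^{(\theta-\tau)bw}(1+\tau w)^{Y-n}\,C_n(Y;\,b+b\tau w).$$
From $\sum_nC_n(Y;\beta)x^n/n!=\exp\big((Y-\beta)x+Y(\log(1+x)-x)\big)$, we see that $C_n(Y;\beta)$ is a linear combination of the monomials $(Y-\beta)^iY^j$ with $i+2j\le n$.

Fix $n$, and suppose that $b/2\le Y\le2b$. One of the laws with generating functions $e^{(\theta-\tau)bw}$ and $(1+\tau w)^{Y-n}$ then has variance $\gg u$. By (15), each factor $w$ contributes $O(u^{-1/2})$. Since $b\tau\le u\le b$,
$$\|\Phi^{(n)}(\tau)\|\ll u^{-n/2}\big(|Y-b|+\sqrt b\big)^n.$$
The complementary event has negligible probability by (4), and $\|\Phi^{(n)}(\tau)\|\le(4H)^n$ always.

Apply Taylor's formula at $\tau=0$ and take expectations. Using (4) and $\mathbb E\,C_k(Y;b)=M^{-k}A_k^y$, we obtain
$$\Big\|\mathbb E(1+\theta w)^Y-\sum_{k<n}\frac{A_k^y\,w^ke^{uw}}{k!(\log t)^k}\Big\|\ll\theta^n(b/u)^{n/2}=\theta^{n/2}.$$
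Choose $n>2J$ so that $\theta^{n/2}\ll L^{-J-1}$. By (3), replacing $A_k^y$ with $A_k$ is negligible.

Theorems 3 and 4 give $A_k\ll H^{\lfloor k/2\rfloor}(\log H)^{\lceil k/2\rceil}$. By (15) and $H\asymp uL$, the $k$th term has norm $O((\log H/L)^{\lceil k/2\rceil})$. So the terms with $k>2J$ may be dropped. Insert the result in (16), and restore the range $2\le t<\sqrt N$ at negligible cost. This proves the inequality.

*Step 3: sharpness.* Assume (HL) and $H\asymp L$, and put $\Delta=(\log H/L)^{J+1}$. Apply the inequality with $J+1$. It shows that the generating function of the remainder at level $J$ is
$$e^{Hw/L}w^{2J+1}(\alpha+\beta w)+o(\Delta)$$
in norm, where $\alpha\ll\Delta$ and $|\beta|\asymp\Delta$ by Theorem 4 and $A_2\sim-H\log H$. At one of the points $z=0$ and $z=-1$, its absolute value is $\gg\Delta$. Hence so is its norm. ∎

### Proof of Corollary 2

Take $J=2$ in Theorem 1. Put $v=1+\log(t/N)$, which has mean $0$ and variance $1$ on $0<t\le N$. For $t\ge\sqrt N$,
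$$u=\lambda\Big(1-\frac v{L-1}+\frac{v^2}{(L-1)^2}+O\Big(\frac{|v|^3}{L^3}\Big)\Big).$$
Since $1/(L-1)=\lambda/H$, Taylor's formula shows that each function $\phi(u)=u^kw^ke^{uw}$ has average
$$\phi(\lambda)+\frac{\lambda^2}{H^2}\Big(\lambda\phi'(\lambda)+\frac{\lambda^2}2\phi''(\lambda)\Big)+O(H^{-3})$$
in norm. For $k=0$ this produces the term $\lambda^2(C_1+C_2/2)/H^2$. For $k\ge2$ only $\phi(\lambda)$ matters, because $A_k/H^k\ll(\log H)/H$.

Now insert $A_2=-H\ell+E(H)$, Theorem 3, and $A_4=3H^2\ell^2+O(H^{2-\delta})$. This gives the stated expansion.

In particular, the error in (1) equals
$$p_m(\lambda)C_2(m;\lambda)\frac{E(H)}{2H^2}+O\Big(\frac{\log^2H}{H^2}\Big).$$
The theorem of [GS] gives $E(x)=\Omega_\pm(x^{1/4})$ for real $x$, where $S_2(x)=2\sum_{d\le x}(x-d)\mathfrak S(\{0,d\})$. Between consecutive integers, $E$ differs from its linear interpolant by $O(1)$. So the same oscillation holds along the integers, which proves the last assertion. ∎
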